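\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}
\newtheorem{Example}[Thm]{Example}

\DeclareMathOperator{\ad}{ad}
\renewcommand{\phi}{\varphi}
\newcommand{\erz}[1]{\langle #1\rangle}
\newcommand{\mk}{\mathfrak{m}}
\newcommand{\pk}{\mathfrak{p}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}

\begin{document}
\title[A linear bound in the restricted Burnside problem]
{A linear bound in the restricted Burnside problem for prime exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Lie algebras satisfying the $n$-th Engel identity over a field
of characteristic $p>n$. We show that such an algebra with $m$ generators is
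nilpotent of class at most $C_1m$ and has dimension at most $C_2^m$, where
$C_1$ and $C_2$ depend only on $n$ and $p$. The associative algebra generated
by the inner derivations is shown to satisfy a polynomial identity, as
conjectured by Zel'manov. It follows that, for every prime $p\ge5$, the class
of the largest finite $m$-generator group of exponent $p$ grows linearly
with $m$, and its order doubly exponentially.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a Lie algebra over a field $k$ of characteristic $p$, and let $n<p$.
We call $L$ an {\sl $n$-Engel\/} algebra if $\ad_x^n=0$ for all $x\in L$.
By $A(L)$ we denote the associative algebra with $1$ generated by the maps
$\ad_x$. A theorem of Kostrikin \cite{K59,Kostr} says that a finitely generated
$n$-Engel algebra is nilpotent. For $n=p-1$ it solves the restricted Burnside
problem for prime exponent: there is a largest finite $m$-generator group
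$R(m,p)$ of exponent $p$. Our subject is the size of these algebras and groups
as a function of $m$.

Our starting point is the paper \cite{CSUW} of Cohen, Steinbach, Ushirobira and
Wales. It shows that a Lie algebra generated by $r$ extremal elements is no
larger than the universal Lie algebra $\Lc_r$ generated by $r$ sandwiches, which
is finite dimensional by a theorem of Zel'manov and Kostrikin \cite{ZK}, and it
takes up the question of how large these universal algebras are. Sandwiches
were introduced in order to prove Kostrikin's theorem, and we answer the
corresponding question in that original setting. The known proofs apply the
sandwich theorem many times in succession, and the number of sandwiches at each
step is exponential in the class reached at the step before. Accordingly the
best general bound for $R(m,p)$, due to Vaughan-Lee and Zel'manov
\cite{VZ1,VZ2}, is a tower of exponentials in $m$ whose height is exponential
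in $p$. Better estimates for $\Lc_r$ would not remove the tower. The class of
$R(m,5)$ is at most $6m$, by \cite{Hig,HNV}, and that of $R(m,7)$ is at most
$51m^8$, by \cite{VL7}. To our knowledge no polynomial bound was known for any
$p\ge11$.

Zel'manov \cite{ZICM} conjectured that each element of an $n$-Engel algebra $L$
generates a nilpotent ideal of bounded class, and also that $A(L)$ satisfies a
polynomial identity. The first conjecture implies a linear bound for the class.
It also implies the second, as Vaughan-Lee and Zel'manov showed. See
\cite[\S1.6 and \S2.3]{ET} for a recent account. We prove both of these
consequences without assuming the first conjecture, which we leave open.

In \S\ref{commsec} we show that a nonzero bracketing cannot involve a large
number of pairwise commuting subalgebras too deeply. This is used in
\S\ref{nilsec} to prove that every sufficiently long product of inner
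derivations generates a nilpotent ideal of $A(L)$ of bounded index, which
already gives a polynomial bound. In \S\ref{pisec} we derive the polynomial
identity. In \S\ref{finsec} we obtain the bounds $C_1m$ for the class and $C_2^m$
for the dimension, and extend them to Lie algebras that are algebraic of degree
at most $n$. The groups are treated in \S\ref{grpsec}, where we find that
\[
m\le \operatorname{class}R(m,p)\le C_1m,\qquad
p^{2^m-1}\le |R(m,p)|\le p^{C_2^m}\qquad(p\ge5),
\]
with $C_1$ and $C_2$ depending only on $p$. Sandwiches enter our argument only
through Theorem \ref{kostr}, which we quote.

\section{General properties of Engel algebras}

From now on $n\ge2$ is fixed and $k$ is a field in which $n!\ne0$. The
$n$-Engel identity is then equivalent to its linearization
\begin{equation}\label{lin}
\sum_{\sigma\in S_n}\ad_{x_{\sigma(1)}}\cdots\ad_{x_{\sigma(n)}}=0,
\end{equation}
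so it is preserved by extension of $k$. All constants below may depend on $n$
and on the characteristic. They do not depend on $k$ otherwise, since every Lie
algebra can be viewed over the prime field.

A {\em bracketing} is an expression built from certain elements, its
{\em entries}, by forming brackets. The expressions met on the way, including
the entries and the whole, are its {\em subbracketings}. A {\em monomial} is a
bracketing $[x_s,[\ldots[x_2,x_1]\ldots]]$. By Jacobi, each bracketing is a
linear combination of monomials with the same entries, and we may prescribe
which entry is to be $x_1$. The first lemma is classical, see \cite{Kostr}.

\begin{Lm}\label{short}
Let $x_1,\ldots,x_r$ be elements of an $n$-Engel algebra.
\begin{enumerate}
\item[(i)] The product $\ad_{x_1}\cdots\ad_{x_r}$ is a linear combination of
products $\ad_{u_1}\cdots\ad_{u_l}$ with $l<n$, where $u_1,\ldots,u_l$ are
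bracketings which together use each of $x_1,\ldots,x_r$ once.
\item[(ii)] If $r=n$ and the $x_i$ commute pairwise, the product is zero.
\end{enumerate}
\end{Lm}

\begin{proof}
Reorder the terms of \eqref{lin} by means of
$\ad_x\ad_y=\ad_y\ad_x+\ad_{[x,y]}$. This expresses
$n!\ad_{x_1}\cdots\ad_{x_n}$ by products of $n-1$ factors, one of which is some
$\ad_{[x_i,x_j]}$. We obtain (ii), and (i) follows by induction on $r$.
\end{proof}

\begin{Thm}[Kostrikin \cite{K59,Kostr}; see also \cite{VL}]\label{kostr}
Every nonzero $n$-Engel algebra over $k$ has a nonzero Abelian ideal. Every
finitely generated one is nilpotent.
\end{Thm}

We write $\gamma(m)$ for the class of the free $n$-Engel algebra on $m$
generators. Let $F$ be the free $n$-Engel algebra on countably many generators.
As \eqref{lin} is multilinear, $F$ is graded by the degree in each generator.
An element of $A(F)$ is zero as soon as it annihilates a generator not occurring
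in it. Hence every homomorphism from $F$ to an $n$-Engel algebra $L$ induces a
homomorphism $A(F)\to A(L)$. A {\em T-ideal} is an ideal of $A(F)$ that is
invariant under all endomorphisms of $F$. By {\em new} generators we mean
distinct generators that do not occur in the elements under discussion.

\section{Some examples}

The following examples show what kind of bound can be expected.

\begin{Example}\label{lower}
Let $k$ have characteristic $p\ge5$ and let $n$ be $p-2$ or $p-1$. By
Razmyslov \cite{Raz}, $F$ is not nilpotent. So no monomial in distinct
generators of $F$ is zero. Taking one monomial for each nonempty set of
generators, we see that $\gamma(m)\ge m$ and that the free $n$-Engel algebra on
$m$ generators has dimension at least $2^m-1$. In characteristic $0$, on the
other hand, $F$ is nilpotent by \cite{Z88}, and our results are not new.
\end{Example}

\begin{Example}\label{fail}
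Some restriction on the characteristic is needed, as a construction of the kind
used in \cite{GL} shows. Let $p$ be odd and let $H$ be the free nilpotent Lie
algebra of class $2$ on $x_1,\ldots,x_m$ in characteristic $p$. Let $M$ be its
restricted enveloping algebra for the zero $p$-map, and form the semi-direct
product $L=H\ltimes M$ with $[M,M]=0$. For $z\in L$ we have
$\ad_z^2L\subseteq M$ and $\ad_z^pM=0$, so $L$ is $(p+2)$-Engel. It is generated
by $m+1$ elements. The product of all $[x_i,x_j]$ with $i<j$ is nonzero in $M$,
so the class of $L$ exceeds $m(m-1)$.
\end{Example}

\section{Commuting subalgebras}\label{commsec}

Put $q=\gamma(n)+1$ and $K=n^3q$. Let $X_1,\ldots,X_K$ be disjoint countably
infinite sets. For $j\ge1$, let $M_j$ be the $n$-Engel algebra generated by these
sets and by $y_1,\ldots,y_j$, subject to the relations
\[
[x,x']=0\qquad(x\in X_a,\ x'\in X_b,\ a\ne b).
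\]
The point of the next result is that $K$ does not depend on $j$.

\begin{Prop}\label{comm}
For each $j\ge1$ there is a number $N$ such that a bracketing in the generators
of $M_j$ is zero whenever it contains each $y_i$ exactly once and has at least
$N$ entries from each $X_a$.
\end{Prop}

\begin{proof}
Suppose that $j$ is the least number for which this fails, and put
$J=\{1,\ldots,j\}$. Let $E\subseteq M_j$ be the span of the bracketings that
contain each $y_i$ exactly once. Let $P\subseteq E$ be the span of those which
have no other entries.

For $i\in J$ and $x\in X_a$, the substitution $y_i\mapsto[x,y_i]$ is an
endomorphism of $M_j$. Denote its restriction to $E$ by $\delta_{i,x}$, and call
$(i,a)$ the {\em type} of this operator. Operators of distinct types commute.
Let $B$ be the algebra with $1$ generated by all $\delta_{i,x}$, and let
$\mk_{i,a}$ be the ideal of $B$ generated by those of type $(i,a)$. These ideals
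commute with each other. Since each $\ad_x$ is a derivation, we have $E=BP$, and
the bracketings in the proposition span
\[
\Bigl(\prod_{a=1}^K\sum_{i\in J}\mk_{i,a}\Bigr)^{N}E .
\]
This space is nonzero for all $N$. Hence there is a set
$D\subseteq J\times\{1,\ldots,K\}$ such that all the sets
\[
H_a=\{i\in J\mid (i,a)\in D\}\qquad(1\le a\le K)
\]
are nonempty and $\mk=\prod_{(i,a)\in D}\mk_{i,a}$ is not nilpotent. Choose $D$
maximal, and put $\pk=\sum_{(i,a)\notin D}\mk_{i,a}$. By maximality, $\mk\pk$ is
nilpotent. By Lemma \ref{short}(ii), no point of $J$ lies in $H_a$ for $n$
values of $a$. Therefore $j>K/n=n^2q$.

Call $w\in P$ {\em negligible} if $\mk^sw\subseteq\pk E$ for some $s$. The
negligible elements form a subspace of $P$. It is a proper subspace. For
otherwise $\mk^sE\subseteq\pk E$ for some $s$, as $P$ is finite dimensional, and
then $\mk^{(s+1)l}E\subseteq(\mk\pk)^lE=0$ for large $l$. In the two lemmas below,
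$w$ is a bracketing with entries $y_1,\ldots,y_j$ which is not negligible.

\begin{Lm}\label{cut}
If $w$ has a subbracketing with entries $y_i$ $(i\in T)$, then
$|H_a\cap T|=1$ for fewer than $n$ values of $a$.
\end{Lm}

\begin{proof}
Suppose $H_{a_l}\cap T=\{i_l\}$ for distinct $a_1,\ldots,a_n$, and take any
$x_l\in X_{a_l}$. By Lemma \ref{short}(ii), $\ad_{x_1}\cdots\ad_{x_n}$
annihilates the subbracketing. Thus
\[
0=\prod_{l=1}^n\Bigl(\sum_{i\in T}\delta_{i,x_l}\Bigr)w
\equiv\delta_{i_1,x_1}\cdots\delta_{i_n,x_n}w\pmod{\pk E}.
\]
As the $x_l$ vary, the operators on the right generate
$\mk_{i_1,a_1}\cdots\mk_{i_n,a_n}$ as a left ideal. This ideal contains $\mk$,
so $w$ is negligible, a contradiction.
\end{proof}

\begin{Lm}\label{edge}
If $[y_i,y_{i'}]$ is a subbracketing of $w$, then $H_a\subseteq\{i,i'\}$ for
some $a$.
\end{Lm}

\begin{proof}
Otherwise choose $i(a)\in H_a\setminus\{i,i'\}$ for each $a$. Let $N$ be the
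number which the proposition provides for $j-1$. Regarding $[y_i,y_{i'}]$ as a
single entry, we see that $w$ is annihilated by every product consisting of $N$
operators of type $(i(a),a)$ for each $a$. The left ideal generated by these
products contains $\mk^N$. So $w$ is negligible, a contradiction.
\end{proof}

We return to the proposition. Call $i\in J$ {\em special} if $\{i\}$ is one of
the $H_a$, and call two distinct points $i,i'$ {\em adjacent} if $\{i,i'\}$ is
one of the $H_a$. By Lemma \ref{cut} with $T=J$, there are fewer than $n$ special
points. Take a monomial $\ad_{y_{i_j}}\cdots\ad_{y_{i_2}}y_{i_1}$ in $P$ which is
not negligible. Among its $j-1$ operators there is a run of at least
$(j-n)/n\ge(n-1)q$ consecutive ones whose indices are not special. Apply Lemma
\ref{short}(i) to this run, and in each resulting term expand the longest factor
into monomials. We find a bracketing $w\in P$, not negligible, with a
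subbracketing
\[
u=[y_{t_l},[\ldots[y_{t_2},y_{t_1}]\ldots]],\qquad l\ge q,
\]
such that $T=\{t_1,\ldots,t_l\}$ contains no special point. We write $w(u')$ for
the result of replacing $u$ by $u'$ in $w$.

For $1\le s<l$, let $U_s$ be the set of points among $t_{s+1},\ldots,t_l$ that
are adjacent to one of $t_1,\ldots,t_s$. Lemma \ref{cut} gives $|U_s|\le n-1$.
We claim the following.
\begin{itemize}
\item[$(*)$] Let $u'$ be the monomial belonging to an ordering
$t_1,\ldots,t_s,t,\ldots$ of $T$. If $t\notin U_s$, then $w(u')$ is negligible.
\end{itemize}
Indeed, as $\ad_{y_t}$ is a derivation, $w(u')$ is a sum of bracketings each of
which contains some $[y_t,y_{t_i}]$ with $i\le s$. These are negligible by Lemma
\ref{edge}.

In particular $t_{s+1}\in U_s$. Moreover, a point of $U_s$ other than $t_{s+1}$
also lies in $U_{s+1}$. So we can color $t_2,\ldots,t_l$ with $n-1$ colors in such
a way that the points of each $U_s$ have distinct colors: when a point first
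enters some $U_s$, give it a color not yet used in that set. Let $c(t)$ be the
color of $t$, and let $z_c$ be the sum of all $y_t$ with $c(t)=c$. The monomial
\[
[z_{c(t_l)},[\ldots[z_{c(t_2)},y_{t_1}]\ldots]]
\]
lies in a subalgebra with $n$ generators and has length $l>\gamma(n)$. So it is
zero, and so is its component of degree $1$ in each $y_t$ $(t\in T)$. This
component is the sum of the monomials $u'$ belonging to those orderings of $T$
which begin with $t_1$ and have the same sequence of colors as $u$.

Suppose that such an ordering first differs from $t_1,\ldots,t_l$ in place
$s+1$, where it has the point $t$. Then $t$ has the color of $t_{s+1}\in U_s$, so
$t\notin U_s$, and $w(u')$ is negligible by $(*)$. The only remaining term is $u$.
Hence $w=w(u)$ is negligible. This contradiction proves the proposition.
\end{proof}

We need a version in which nothing is assumed to commute. Suppose that the
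entries of a bracketing are divided into $K$ {\em families} and a nonempty set
of {\em extra} entries. A subbracketing $[v,v']$ is {\em mixed} if $v$ and $v'$ are
entries from distinct families.

\begin{Cor}\label{mixed}
For all $j,r\ge1$ there is a number $N(j,r)$ with the following property. In an
$n$-Engel algebra, a bracketing with at most $j$ extra entries and at least
$N(j,r)$ entries in each of the $K$ families is a linear combination of
bracketings with the same entries, each having at least $r$ mixed subbracketings.
\end{Cor}

\begin{proof}
We may take the entries to be distinct generators of $F$. If $N(j,1)$ is large,
Proposition \ref{comm} puts the bracketing in the ideal generated by the mixed
brackets. Taking multilinear components gives the case $r=1$. Now regard a mixed
subbracketing as one more extra entry. By induction, the larger of $N(j,1)$ and
$N(j+1,r-1)+1$ can serve as $N(j,r)$.
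\end{proof}

\section{Long products generate nilpotent ideals}\label{nilsec}

In this section we put $A=A(F)$, and $\erz{Z}$ denotes the ideal of $A$
generated by $Z$.

\begin{Thm}\label{nil}
There are numbers $h$ and $g$ such that, for every $n$-Engel algebra $L$ and all
$z_1,\ldots,z_h\in L$, the ideal of $A(L)$ generated by
$\ad_{z_h}\cdots\ad_{z_1}$ has $g$-th power zero.
\end{Thm}

For the proof we may extend $k$, and so we assume that it is infinite. Let $\Nc$
be the set of all $w\in A$ for which $\erz{w}$ is nilpotent. An endomorphism of
$F$ agrees with a surjective one on any given finite set of generators. Hence a
relation $w_1Aw_2A\cdots w_lA=0$ is preserved when an endomorphism is applied to
all the $w_i$. In particular, $\Nc$ is a T-ideal. By a {\em copy} of an element of
$F$ or $A$ we mean its image under a permutation of the generators. The next
lemma is a variant of Gauss's lemma on contents. The copies in it are allowed to
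have generators in common.

\begin{Lm}\label{gauss}
Let $w_1,\ldots,w_K$ be copies of $w\in A$. If $\erz{w_1}\cdots\erz{w_K}$ is
nilpotent, then $w\in\Nc$.
\end{Lm}

\begin{proof}
Choose distinct $\lambda_1,\ldots,\lambda_K\in k$. By Lagrange interpolation on
the generators, there are endomorphisms $\phi_\lambda$ of $F$, depending
polynomially on $\lambda\in k$, with $\phi_{\lambda_a}(w_a)=w$ for all $a$. Then
$f_a(\lambda)=\phi_\lambda(w_a)$ is a polynomial with coefficients in $A$, and there
is an $l$ such that
\begin{equation}\label{poly}
\bigl(f_1(\lambda)A\cdots f_K(\lambda)A\bigr)^l=0\qquad\text{for all }\lambda\in k.
\end{equation}
Suppose $w\notin\Nc$. Among the finitely many coefficients of $f_1,\ldots,f_K$,
choose a maximal set $Z$ such that $\erz{w}$ is not nilpotent modulo $\erz{Z}$.
As $f_a(\lambda_a)=w$, each $f_a$ has a coefficient outside $Z$. Let $b_a$ be the
highest one. Comparing leading coefficients modulo $\erz{Z}$ in \eqref{poly}, we get
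$(\erz{b_1}\cdots\erz{b_K})^l\subseteq\erz{Z}$. But by maximality each
$\erz{b_a}+\erz{Z}$ contains a power of $\erz{w}$. Hence so does $\erz{Z}$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Let $\Nc'$ be the sum of all T-ideals that are nilpotent modulo $\Nc$. Every
finitely generated T-ideal contained in $\Nc'$ is nilpotent modulo $\Nc$. If
$\ad F\subseteq\Nc'$, it follows that $\ad_{z_h}\cdots\ad_{z_1}\in\Nc$ for some $h$
and distinct generators $z_i$. This gives the theorem, by substitution. So suppose
that the image of $\ad F$ in $A/\Nc'$ is nonzero.

By Theorem \ref{kostr}, this image has a nonzero Abelian ideal. Choose $c\in F$
which maps to a nonzero element of that ideal. Let $R$ be the T-ideal generated by
the elements $\ad_{[uc,u'c]}$, where $u$ and $u'$ are products of fewer than $n$
maps $\ad_y$ with new generators $y$. Then $R$ is a finitely generated T-ideal
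contained in $\Nc'$, so $R^s\subseteq\Nc$ for some $s$. By Lemma \ref{short}(i),
\begin{equation}\label{inR}
\ad_{[v,v']}\in R\quad\text{if $v,v'$ lie in the ideal of $F$ generated by one
copy of $c$.}
\end{equation}
Put
\[
j=nK,\qquad N=N(j,js),\qquad t=(K-1)N.
\]

We first construct an element $w\notin\Nc$. Let $I$ be the ideal of $F$ generated
by all endomorphic images of $c$, and let $I^t$ be the $t$-th term of its lower
central series. For every ideal $Y$ of $F$ we have $A\ad Y=(\ad Y)A$. The T-ideal
$A\ad I$ is not nilpotent modulo $\Nc$, because $\ad_c\notin\Nc'$. By Lemma
\ref{short}(i), its $nt$-th power lies in $A\ad(I^t)$. So there are
$v_1,\ldots,v_N\in I^t$ with
\[
w=\ad_{v_1}\cdots\ad_{v_N}\notin\Nc .
\]
By linearity we may assume that each $v_i$ is a bracketing whose entries are $t$
endomorphic images of $c$ and some generators. Replace these $Nt$ images by copies
of $c$, each in its own set of new generators. The old $w$ is an endomorphic image
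of the new one, so we still have $w\notin\Nc$.

Next we make $K$ overlapping copies of $w$. For every unordered pair
$\{(a,i),(b,l)\}$ with $1\le a,b\le K$, $a\ne b$ and $1\le i,l\le N$, take a copy of
$c$ in its own set of new generators. Each $(a,i)$ belongs to exactly $t$ pairs,
and no pair contains both $(a,i)$ and $(a,i')$ with $i\ne i'$. Hence for each $a$ there
is a copy
\[
w_a=\ad_{v_{a,1}}\cdots\ad_{v_{a,N}}
\]
of $w$ such that the $t$ copies of $c$ in $v_{a,i}$ are those of the pairs
containing $(a,i)$. For $a\ne b$, the bracketings $v_{a,i}$ and $v_{b,l}$ share a copy
of $c$. So \eqref{inR} gives
\begin{equation}\label{cross}
\ad_{[v_{a,i},v_{b,l}]}\in R\qquad(a\ne b).
\end{equation}

Now let $u_1,\ldots,u_{K-1}$ be products of fewer than $n$ maps $\ad_y$ with new
generators $y$, and let $y_0$ be one more new generator. We view
\[
w_1u_1w_2u_2\cdots u_{K-1}w_K\,y_0
\]
as a bracketing in which $v_{a,1},\ldots,v_{a,N}$ form the $a$-th family and the
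new generators, at most $j$ in number, are the extra entries. By Corollary
\ref{mixed}, it is a linear combination of bracketings with $js$ mixed
subbracketings. Keeping these subbracketings intact, expand into monomials with
innermost entry $y_0$. Each monomial is a product of inner derivations applied to
$y_0$. The other extra entries cut this product into at most $j$ segments, and one
of the segments contains at least $s$ mixed brackets. By \eqref{cross}, that segment
lies in $R^s\subseteq\Nc$.

Thus $w_1u_1\cdots u_{K-1}w_K$ lies in an ideal generated by finitely many elements
of $\Nc$, none of which involves the extra entries. There are finitely many choices
for the lengths of the $u_a$. Let $Q$ be the ideal generated by all the elements of
$\Nc$ so obtained. It is nilpotent. Substituting arbitrary elements of $F$ for the
extra entries and using Lemma \ref{short}(i), we find
\[
w_1Aw_2A\cdots Aw_K\subseteq Q .
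\]
By Lemma \ref{gauss} we have $w\in\Nc$, a contradiction.
\end{proof}

\begin{Remark}
A word of length $hgm^h$ in $m$ letters contains $g$ disjoint occurrences of some
word of length $h$. So Theorem \ref{nil} gives $\gamma(m)\le hgm^h$. Nilpotent ideals
generated by commutators are also the source of the polynomial bound for exponent
$7$ in \cite{VL7}.
\end{Remark}

\section{$A(L)$ satisfies a polynomial identity}\label{pisec}

For the moment, let $A$ be any associative $k$-algebra with $1$, and let $L$ be a
Lie subalgebra of $A$. For $e=\sum e_\sigma\sigma\in kS_d$, let $T(e)$ be the ideal
of $A$ spanned by all
\[
\sum_{\sigma\in S_d}e_\sigma\,a_0x_{\sigma(1)}a_1\cdots x_{\sigma(d)}a_d
\qquad(x_i\in L,\ a_i\in A).
\]
For nonzero $e\in kS_d$ and $e'\in kS_{d'}$, the element $e\otimes e'\in kS_{d+d'}$ is
nonzero, and $T(e\otimes e')\subseteq T(e)T(e')$. In the algebra $A(L)$ we use this
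notation with respect to $\ad L$. Our aim is the following result.

\begin{Thm}\label{sparse}
There are a number $d$ and a nonzero $e\in kS_d$ such that $T(e)=0$ in $A(L)$ for
every $n$-Engel algebra $L$.
\end{Thm}

\begin{defn}
A right ideal $W$ of $A$ is {\em thin}, of degree $d$, if there is a nonzero
$e\in kS_d$ such that
\begin{equation}\label{thin}
\sum_{\sigma\in S_d}e_\sigma\,x_{\sigma(1)}v_1x_{\sigma(2)}v_2\cdots x_{\sigma(d)}v_d=0
\qquad(x_i\in L,\ v_i\in W).
\end{equation}
A finite sequence of integers is {\em $d$-good} if it has no strictly decreasing
subsequence of length $d$.
\end{defn}

The first lemma is Latyshev's argument \cite{Lat}.

\begin{Lm}\label{good}
A $d$-good sequence is a disjoint union of fewer than $d$ weakly increasing
subsequences, and $r$ distinct integers have at most $d^{2r}$ orderings that are
$d$-good. If \eqref{thin} holds, then $x_{i_1}v_1\cdots x_{i_r}v_r$, with $x_i\in L$ and
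$v_i\in W$, is a linear combination of the products obtained from it by $d$-good
rearrangements of $i_1,\ldots,i_r$. The coefficients depend only on $e$ and
$i_1,\ldots,i_r$.
\end{Lm}

\begin{proof}
Label each term of the sequence by the greatest length of a strictly decreasing
subsequence ending there. Terms with the same label increase weakly. An ordering
of distinct integers is determined by the labels of the places together with the
labels of the values. This proves the first sentence. If $i_1,\ldots,i_r$ has $d$
strictly decreasing terms, then \eqref{thin}, applied in these $d$ places, expresses
the product by others with lexicographically smaller sequences. The rest follows by
induction.
\end{proof}

\begin{Lm}\label{grow}
If $W$ is a thin right ideal, then so is $W+LW$.
\end{Lm}

\begin{proof}
Let $W$ be thin of degree $d$, and fix $r\ge1$. The group $S_r$ acts on functions
$L^r\to A$ by permuting the arguments. Let $V_j$ be the span of all functions
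\[
(x_1,\ldots,x_r)\mapsto
(a_1x_{\sigma(1)}y_1v_1)\cdots(a_rx_{\sigma(r)}y_rv_r),
\]
where $\sigma\in S_r$, $a_i\in A$, $v_i\in W$, and where, for some set $Y$ of at most
$j$ indices, $y_i\in L$ for $i\in Y$ and $y_i=1$ for $i\notin Y$. This gives a chain of
$S_r$-modules $0=V_{-1}\subseteq V_0\subseteq\cdots\subseteq V_r$.

Fix $Y$ with $|Y|=j$, and fix the $a_i$, $y_i$, $v_i$. For a permutation $\tau$ of $Y$,
let $\Phi_{\sigma,\tau}$ be the above function with $y_{\tau(i)}$ in place of $y_i$ for
$i\in Y$. The $\Phi_{\sigma,\tau}$ span a submodule of $V_j$. We claim that its image in
$V_j/V_{j-1}$ has dimension at most $(2d^4)^r$.

Let $\Psi_{\sigma,\tau}$ arise from $\Phi_{\sigma,\tau}$ by writing
$[x_{\sigma(i)},y_{\tau(i)}]$ instead of $x_{\sigma(i)}y_{\tau(i)}$ for all $i\in Y$. From
\[
axyv=a[x,y]v+(ay)xv
\]
we see that $\Phi_{\sigma,\tau}\equiv\Psi_{\sigma,\tau}$ modulo $V_{j-1}$. In
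$\Psi_{\sigma,\tau}$, each of the elements $x_{\sigma(i)}$ $(i\notin Y)$ and
$[x_{\sigma(i)},y_{\tau(i)}]$ $(i\in Y)$ of $L$ is followed by an element of $W$. Apply
Lemma \ref{good} to the first group of elements and then to the second, ordering
both by $\sigma(i)$. This reduces us to pairs $(\sigma,\tau)$ for which $\sigma$ is $d$-good
both on $Y$ and on its complement. Now return to $\Phi_{\sigma,\tau}$ and apply Lemma
\ref{good} to the elements $y_{\tau(i)}$. This makes $\tau$ $d$-good and does not change
$\sigma$. At most $2^rd^{2r}d^{2r}$ pairs remain, which proves the claim. Consequently,
every simple subquotient of $V_r$ has dimension at most $(2d^4)^r$.

For suitable $r$, however, $kS_r$ has a larger simple module. Let $p$ be the
characteristic of $k$, or $p=2$ in characteristic $0$. The partition
$((p-1)l,(p-1)(l-1),\ldots,p-1)$ of $r=(p-1)l(l+1)/2$ has all its hook lengths prime
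to $p$ and less than $pl$. Its Specht module is therefore simple over $k$ (see
\cite{JK}), and by the hook formula it has dimension at least
$r!/(pl)^r\ge(l/12)^r$. Take $l>24d^4$, and let $e'\in kS_r$ be a primitive idempotent
belonging to this module. Then $e'$ annihilates all other simple modules, and hence
$e'V_r=0$. This says that \eqref{thin} holds for $e'$ and $W+LW$.
\end{proof}

\begin{Lm}\label{remove}
If $G$ is a thin two-sided ideal of $A$, then $T(e')G$ is nilpotent for some
$e'\ne0$.
\end{Lm}

\begin{proof}
Let $e\in kS_d$ satisfy \eqref{thin} for $G$. We use induction on $d$, for all
algebras at once. If $d=1$, then $T(e)G=0$. Let $d>1$. Renumbering the $x_i$, we may
assume that $e_\sigma\ne0$ for some $\sigma$ with $\sigma(1)=1$. Let $G'$ be the ideal
generated by all
\begin{equation}\label{fs}
f=\sum_{\sigma(1)=1}e_\sigma\,x_{\sigma(2)}v_2\cdots x_{\sigma(d)}v_d
\qquad(x_i\in L,\ v_i\in G).
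\end{equation}
The image of $G$ in $A/G'$ is thin of degree $d-1$. So $(T(e'')G)^l\subseteq G'$ for
some $l$ and some $e''\ne0$.

For each $f$ as in \eqref{fs}, the identity \eqref{thin} takes the form
\begin{equation}\label{move}
x\,v\,f=\sum_\nu b_\nu\,v\,c_\nu\,x\,v_\nu\qquad(x\in L,\ v\in G),
\end{equation}
where $b_\nu,c_\nu\in A$ and $v_\nu\in G$ do not depend on $x$ and $v$. Consider a function
\[
\Phi(x_1,\ldots,x_d)=a_0x_1a_1x_2\cdots a_{d-1}x_d\,v\,f_1a_1'f_2a_2'\cdots f_da_d'
\]
on $L^d$, with $a_i,a_i'\in A$, $v\in G$, and $f_1,\ldots,f_d$ as in \eqref{fs}. The
product between $x_1$ and $f_1$ lies in $G$, so \eqref{move} moves $x_1$ into the place
of $f_1$. In the same way we then move $x_2$ into the place of $f_2$, and so on. In the
end $\Phi$ is written as a sum of functions $bx_1v_1\cdots x_dv_d$ with constant
$b\in A$ and $v_i\in G$. Hence
$\sum_\sigma e_\sigma\Phi(x_{\sigma(1)},\ldots,x_{\sigma(d)})=0$. This proves
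$T(e)G(G')^d=0$. For $e'=e\otimes e''$ we conclude that $(T(e')G)^{1+ld}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
It suffices to treat $A=A(F)$. Let $z_1,z_2,\ldots$ be distinct generators, and put
$w_0=1$ and $w_l=\ad_{z_l}\cdots\ad_{z_1}$. We show by downward induction on $l$ that
$\erz{w_l}T(e)$ is nilpotent for some $e\ne0$. For $l=h$ this holds by Theorem
\ref{nil}.

Suppose $(\erz{w_{l+1}}T(e))^s=0$, and put $W=w_lT(e)$. For $x\in F$ there is a
surjective endomorphism of $F$ which fixes $z_1,\ldots,z_l$ and sends $z_{l+1}$ to $x$.
It maps $T(e)$ onto itself. Thus $\ad_xv_1\cdots\ad_xv_s=0$ for all $x\in F$ and
$v_i\in W$. Linearizing in $x$, we see that $W$ is thin. By Lemma \ref{short}(i) and
$n-1$ applications of Lemma \ref{grow}, the ideal $AW=\erz{w_l}T(e)$ is thin. By Lemma
\ref{remove}, $T(e')\erz{w_l}T(e)$ is nilpotent for some $e'\ne0$. Hence so is
$\erz{w_l}T(e\otimes e')$, which completes the induction.

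For $l=0$ we obtain a nonzero $e$ with $T(e)$ nilpotent. A tensor power of $e$ is as
required.
\end{proof}

Zel'manov's conjecture now follows by the counting argument of Vaughan-Lee and
Zel'manov, cf.\ \cite[\S2.3]{ET}.

\begin{Cor}\label{pi}
There is a nonzero associative polynomial which is an identity of $A(L)$ for every
$n$-Engel algebra $L$.
\end{Cor}

\begin{proof}
Let $a_1,\ldots,a_r\in A(F)$ be products of $l_1,\ldots,l_r<n$ maps $\ad_y$, all with
distinct generators $y$. By Theorem \ref{sparse} and Lemma \ref{good} with $W=A(F)$,
the products $a_{\sigma(1)}\cdots a_{\sigma(r)}$ span a space of dimension at most
$d^{2nr}$. There are $n^r$ choices for $l_1,\ldots,l_r$. If $r!>n^rd^{2nr}$, one nontrivial
linear relation between the products holds for all these choices. By Lemma
\ref{short}(i), it is an identity of $A(L)$.
\end{proof}

\section{The finitely generated case}\label{finsec}

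We come to the main result. By Example \ref{lower}, neither of its two bounds can be
improved in general, apart from the constants.

\begin{Thm}\label{main}
There are constants $C_1$ and $C_2$, depending only on $n$ and the characteristic,
such that every $n$-Engel algebra $L$ over $k$ with $m$ generators is nilpotent of
class at most $C_1m$ and has dimension at most $C_2^m$.
\end{Thm}

\begin{proof}
Let $x_1,\ldots,x_m$ generate $L$. Take $d$ from Theorem \ref{sparse}, and put
$C_1=d\gamma(d)$. By Lemma \ref{good}, each product $\ad_{x_{i_1}}\cdots\ad_{x_{i_r}}$
is a linear combination of products of the same length for which $i_1,\ldots,i_r$ is
$d$-good.

Split a $d$-good sequence into fewer than $d$ weakly increasing subsequences. Cut it
in front of each term at which one of these subsequences strictly increases. Each
subsequence causes at most $m-1$ cuts, so we obtain at most $dm$ segments. Within a
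segment every subsequence is constant, so the segment involves at most $d-1$ of the
generators. If it has length at least $\gamma(d)$, the corresponding product of inner
derivations annihilates $L$, by the definition of $\gamma(d)$. Hence all products of
length $C_1m$ vanish, and the class of $L$ is at most $C_1m$.

A $d$-good sequence of length $r$ is determined by the distribution of its places
over the subsequences, together with the multiplicity of each of $1,\ldots,m$ in each
subsequence. So there are at most $d^r2^{r+dm}$ of them. It follows that
\[
\dim L\le m\dim A(L)\le C_1m^2(2d)^{C_1m}2^{dm},
\]
which is at most $C_2^m$ for a suitable $C_2$.
\end{proof}

In \cite[\S4]{CSUW}, a Lie algebra generated by extremal elements is bounded by
discarding the terms of lower degree in its relations. The same device applies here.

\begin{Cor}\label{alg}
Let $k$ be infinite, and let $L$ be a Lie algebra over $k$ with $m$ generators.
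Suppose that each $\ad_x$ is a root of a nonzero polynomial of degree at most $n$.
Then $L$ is linearly spanned by the bracketings of length at most $C_1m$ in the
generators, and $\dim L\le C_2^m$.
\end{Cor}

\begin{proof}
Take $x_1,\ldots,x_n,y\in L$, and put $\Lambda=k[t_1,\ldots,t_n]$ and
$x=\sum t_ix_i\in L\otimes\Lambda$. The vectors $y,\ad_xy,\ldots,\ad_x^ny$ become linearly
dependent under every specialization of the $t_i$ in $k$. So over the quotient field of
$\Lambda$ they span an $\ad_x$-invariant space $U$ of dimension at most $n$. The
$\Lambda$-module $U\cap(L\otimes\Lambda)$ is invariant and spans $U$. It is finitely
generated, since it lies in $L'\otimes\Lambda$ for a finite dimensional subspace $L'$ of
$L$. As $\Lambda$ is integrally closed, the characteristic polynomial of $\ad_x$ on $U$ has
its coefficients in $\Lambda$. Hence $\ad_x^ny\in\sum_{l<n}\Lambda\ad_x^ly$.

Compare the coefficients of $t_1\cdots t_n$. We find that the left side of \eqref{lin},
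applied to $y$, is a linear combination of monomials whose entries are $y$ and a proper
subset of $x_1,\ldots,x_n$. So the graded Lie algebra associated with the filtration of
$L$ by length in the generators is $n$-Engel. It has $m$ generators, and Theorem
\ref{main} applies to it.
\end{proof}

\section{Groups of prime exponent}\label{grpsec}

\begin{Thm}\label{group}
For every prime $p\ge5$ there are constants $C_1$ and $C_2$ such that, for all $m\ge1$,
\[
m\le \operatorname{class}R(m,p)\le C_1m
\qquad\text{and}\qquad
p^{2^m-1}\le |R(m,p)|\le p^{C_2^m}.
\]
\end{Thm}

\begin{proof}
The graded Lie ring of the lower central series of $R(m,p)$ is a Lie algebra over the
field with $p$ elements. It has $m$ generators, and the same class and order as the
group. It is $(p-1)$-Engel, see \cite{Kostr,VL}. So the upper bounds follow from Theorem
\ref{main}.

The lower bounds are well-known consequences of Razmyslov's theorem \cite{Raz} that the
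finite groups of exponent $p$ have unbounded class. Let $g_1,\ldots,g_m$ be the standard
generators. For a nonempty set $Y\subseteq\{1,\ldots,m\}$, let $c_Y$ be the left-normed
commutator of the $g_i$ $(i\in Y)$, taken in increasing order. Then $c_Y\ne1$, for otherwise
$c_Y$ would be a law in all finite groups of exponent $p$. So the class is at least $m$.
The endomorphism which fixes $g_i$ for $i\in Y$ and kills the other generators fixes $c_Y$,
and it kills $c_{Y'}$ whenever $Y'\not\subseteq Y$. Hence, if the sets $Y$ are listed by
increasing size, no $c_Y$ lies in the subgroup generated by the later ones. This gives a
chain of $2^m-1$ proper inclusions of subgroups, and so the bound on the order.
\end{proof}

\begin{Remark}
Our proof gives no useful estimate for the dependence of $C_1$ and $C_2$ on $p$. It does
not extend to exponent $p^i$ with $i>1$, where Lemma \ref{short} is not available; compare
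Example \ref{fail}. Nor does it determine the growth of the algebras $\Lc_r$ of \cite{CSUW},
which satisfy no common Engel identity. The first of the two conjectures quoted in the
introduction amounts to the assertion that Theorem \ref{nil} holds with $h=1$. We do not
know whether this is so.
\end{Remark}

\end{document}
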